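# Colouring segments and convex sets with (log log n)^{O(1)} colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $n$ segments in the plane with bounded clique number can be properly coloured with $(\log\log n)^{O(1)}$ colours. The best previous bound was $O(\log n)$, even for triangle-free families. The new bound matches the lower bound of Pawlik et al. up to the exponent. It also holds for convex sets, for pseudo-segments, and for connected unions of boundedly many of either.

## 1. Introduction

Graph-theoretic terms applied to a family of sets refer to its intersection graph. Logarithms are to base 2. *Pseudo-segments* are simple arcs, any two of which have at most one common point.

Answering a question of Erdős, Pawlik et al. [11] constructed triangle-free families of $n$ segments with chromatic number $\Omega(\log\log n)$. They asked how large the chromatic number of such a family can be [11, Problem 1]. The best upper bound has been $O(\log n)$, due to McGuinness [10]; see [14, §1.4] for a recent account. For clique number at most $\omega$, the following upper bounds were known.

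- $O_\omega(\log n)$ for segments (Suk [13]), for curves with boundedly many pairwise intersections (Rok and Walczak [12]), and for convex sets (by halving, from Lasoń et al. [9]).
- $(\log n)^{O(\log\omega)}$ for arbitrary curves (Fox and Pach [5]).
- $O(\log\log n)$ for triangle-free families of axis-parallel rectangle boundaries [7] or L-shapes [16], and $O_\omega((\log\log n)^{\omega-1})$ for rectangle and subtree overlap graphs [8].

Qualitatively, Abrishami et al. [1] showed that cliques and Burling graphs are the only causes of large chromatic number in string graphs.

**Theorem 1.** *For every $\omega$ there is a constant $C$ with the following property. Let $\mathcal A$ be a finite family of compact convex sets, or a finite family of pseudo-segments, in the plane. Let $\mathcal F$ be a family of $n\ge2$ connected sets, each a union of at most $k$ members of $\mathcal A$. If $\mathcal F$ has clique number at most $\omega$, then*
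$$\chi(\mathcal F)\le (k+1+\log\log n)^C .$$

For example, this covers arbitrary polygonal paths with at most $k$ edges. With the constructions of [11] and [15], it gives the following.

**Corollary.** *Fix $\omega\ge2$. Among families of $n$ segments with clique number at most $\omega$, the maximum chromatic number is $(\log\log n)^{\Theta(1)}$ and the minimum independence number is $n/(\log\log n)^{\Theta(1)}$. The same holds for convex sets and for pseudo-segments.*

This answers the problem of Pawlik et al. up to the exponent. We do not determine the exponent, and the proof gives no explicit $C$. We also do not prove the analogous bound for arbitrary curves, a possibility mentioned in the survey part of [3].

**Method.** We use the pillar method of Davies, Krawczyk, McCarty and Walczak [3], which originates in [4]. One orders a set of cuts, called pillars, by divide and conquer, and assigns each object to the first pillar it meets. Then $N$ pillars cost only about $\log N$ palettes, so an exponential bound on the number of pillars gives a polynomial bound on the number of colours.

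Our families are not grounded, so we first find a grounded structure inside them, called a comb. We then use pillars twice: along the comb, and on the $O(\log n)$ length scales of the comb. The second use is suggested by the on-line arguments of [7, 8].

Sections 3 and 4 adapt the multicover and clique-control arguments of Chudnovsky, Scott and Seymour [2]. We give proofs because we need polynomial losses.

## 2. Conventions

### Geometry

Members of $\mathcal F$ are called *objects*. An object *meets* itself, while *adjacent* objects are distinct. We work on the sphere.

We may replace the members of $\mathcal A$ by closed polygonal disks, called *atoms*, without changing which pairs intersect. We can arrange that intersecting atoms have a common interior point, and that the following holds.

**(P)** Any two points of an atom are joined inside it by a polygonal arc that meets every atom in a connected or empty set.

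For convex sets, choose a point in each set and in each nonempty pairwise intersection. Replace each set by the convex hull of its chosen points, and enlarge it slightly.

For pseudo-segments, view their union as a plane graph and redraw it polygonally. Thicken vertices to disks and edges to strips. Two atoms then share at most one vertex disk, and an arc running monotonically along an atom satisfies (P).

Arcs as in (P) are called *straight*. Their subarcs are also straight. Each object has its own list of at most $k$ atoms. All geometric sets below are piecewise linear.

We will use the following standard fact. If two connected sets in a disk join alternating pairs of boundary points, then they intersect.

### Small and big sets

We prove Theorem 1 by induction on $\omega$. The case $\omega=1$ is trivial. Put $\lambda=k+1+\log\log n\ge 2$.

Suppose the theorem holds for $\omega-1$ and fails for $\omega$. Then for each $\nu\in\mathbb N$ there is a family $\mathcal F_\nu$ with clique number at most $\omega$ and $\chi(\mathcal F_\nu)>\lambda_\nu^\nu$.

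To avoid tracking exponents, fix a non-principal ultrafilter on $\mathbb N$. From now on every number, object, set and map is a sequence indexed by $\nu$, and we suppress the index. Inequalities and incidences are required to hold for almost all $\nu$, in the sense of the ultrafilter. A *constant* does not depend on $\nu$.

- A number is **small** if it is at most $\lambda^C$ for some constant $C$.
- A set of objects is **small** if its chromatic number is small. Otherwise it is **big**.
- **Few** means at most $2^c$, where $c$ is small.

Thus $\mathcal F$ is big, $k$ is small, and $\log n$ items are few. We use two facts throughout.

**(F1)** If every member of a family of sets is small, then their chromatic numbers have a common small bound. Indeed, choose the worst member for each $\nu$. Hence a union of a small number of small sets is small, and every big set has a big connected component.

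**(F2)** The objects meeting a given object form a small set, by the induction hypothesis.

### Pillars

The following is the divide-and-conquer lemma [3, Lemma 8], in the form we need.

**Lemma 2.** *Let $P$ be a finite subset of a linear order. We can give each point of $P$ one of $\lceil\log(|P|+1)\rceil$ depths, and each interval $I$ meeting $P$ a pillar in $I\cap P$, so that intervals with distinct pillars of equal depth are disjoint.*

*Proof.* Give the median of $P$ depth 1 and recurse on both sides. Between two points of equal depth there is then a point of smaller depth. Let the pillar of $I$ be its point of least depth. If two intervals with distinct pillars of equal depth intersected, one of them would contain a point of smaller depth. ∎

## 3. Two consequences of planarity

**Lemma 3.** *There is a constant $M$ for which the following configuration does not exist:*

- *pairwise disjoint connected sets $A_1,\dots,A_M,B_1,\dots,B_M$;*
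- *connected sets $E_{is}$, for $1\le i,s\le M$, where $E_{is}$ meets $A_i$, $B_s$ and none of the other $2M-2$ sets;*
- *objects $b_{is}$ such that, whenever $i\ne j$, $s\ne t$ and $E_{is}$ meets $E_{jt}$, the objects $b_{is}$ and $b_{jt}$ are adjacent.*

*Proof.* For $i<j$ and $s<t$, record whether $E_{is}$ meets $E_{jt}$ and whether $E_{it}$ meets $E_{js}$. By the product Ramsey theorem, both answers are constant on a square subgrid of side $\max(3,\omega+1)$.

If either answer is yes, a diagonal of this subgrid gives a clique of size $\omega+1$. Otherwise we obtain a drawing of $K_{3,3}$ in which edges without a common endpoint are disjoint. This contradicts the Hanani–Tutte theorem. ∎

A *test* on a big set $Z$ is a pair $(f,g)$ of maps defined on $Z$. The values of $f$ are objects. The values of $g$ lie either in $\mathcal F$ or in some family of pairwise disjoint connected sets. The test is *sparse* if $\{z\in Z: f(z)\text{ meets }g(z')\}$ is small for every $z'\in Z$.

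**Lemma 4.** *Given a constant number of sparse tests on a big set $Z$, there are pairwise disjoint $z_1,\dots,z_M\in Z$ such that $f(z_s)\cap g(z_t)=\emptyset$ for every given test $(f,g)$ and all $s\ne t$.*

*Proof.* Add the test $(\mathrm{id},\mathrm{id})$, which is sparse by (F2). Let $R(z')$ be the set of $z$ such that $f(z)$ meets $g(z')$ for some test. Every $R(z')$ is small.

The relation $R$ has bounded VC-dimension. To see this, suppose that objects shatter, by intersection, a large enough set of values of some $g$. By Ramsey's theorem, $2M$ of these values are pairwise disjoint; call them $A_i$ and $B_s$. Take $E_{is}=b_{is}$ to be an object meeting exactly $A_i$ and $B_s$ among them. This contradicts Lemma 3. Finally, bounded VC-dimension is preserved by duality, complements, pullbacks and a constant number of unions.

By the minimax theorem, there is a probability distribution on $Z$ for which one of the following holds:

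1. every set $\{z':z\in R(z')\}$ has measure at least $1/2$;
2. every set $Z\setminus R(z')$ has measure at least $1/2$.

The $\varepsilon$-net theorem [6] says that, in a set system of bounded VC-dimension, a constant number of points hit all sets of measure at least $1/2$. In case 1, a constant number of sets $R(z')$ would therefore cover $Z$, which is impossible. In case 2, a constant number of sets $\{z':z\notin R(z')\}$ cover $Z$. One of these is big, say the one for $z=z_1$.

Replace $Z$ by $\{z':z_1\notin R(z')\}\setminus R(z_1)$ and repeat until $M$ objects are chosen. ∎

In each application we will have connected sets $E_i(z)$, for $1\le i\le M$, each contained in a union of a constant number of objects. By (F2), every test $(\mathrm{id},g)$ with $g\colon Z\to\mathcal F$ is sparse. So we may, and always will, also require that $E_i(z_s)$ misses $z_t$ for $s\ne t$. We then apply Lemma 3 with $B_s=z_s$ and $E_{is}=E_i(z_s)$.

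## 4. Covers

A **cover** is a triple $(Q,S,Z)$ of sets of objects such that:

- $Q$ is a nonempty clique;
- every member of $S$ is adjacent to every member of $Q$;
- $Z$ is big, and each of its members meets some member of $S$ and no member of $Q$.

The three sets are necessarily disjoint. The *rank* of the cover is $|Q|$. The cover is *in* $Y$ if $Q\cup S\cup Z\subseteq Y$. A sequence of covers $(Q_i,S_i,Z_i)$ is *nested* if the $(i+1)$-st is in $Z_i$ for each $i$.

**Lemma 5.** *Every big set contains a cover of rank 1.*

*Proof.* We first show that the graph induced on any big set has a big ball of radius 7. The argument uses distance layers and McGuinness's block decomposition.

Take the distance layers $L_0,L_1,\dots$ from a vertex of a big component. Some $L_r$ is big, and we may assume $r\ge3$. Let $Z$ be a big component of $L_r$.

The union of the objects in $L_0,\dots,L_{r-2}$ is connected and misses $\bigcup Z$. After removing a thin open neighbourhood of this union from the sphere, the component containing $\bigcup Z$ is a closed disk $\Delta$. For $y\in Z$, let $\hat y$ consist of $y$ and an arc in $\Delta$ from $y$ to $\partial\Delta$, drawn inside a neighbour of $y$ in $L_{r-1}$. Order $Z$ by the ends of these arcs along $\partial\Delta$, breaking ties arbitrarily.

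In the intersection graph $\hat G$ of the sets $\hat y$, take the distance layers from the first object $y_0$. Some layer $W$ is big. Cut $W$ into consecutive parts of chromatic number $\lfloor\chi(W)/3\rfloor$, the last possibly smaller. There is an edge $yy'$ between non-consecutive parts, since otherwise two palettes would suffice. So a big set $B\subseteq W$ lies between $y$ and $y'$.

For $w\in B$, the union of a shortest path in $\hat G$ from $w$ to $y_0$ meets $\hat y\cup\hat y'$, by alternation. Only the first two vertices of this path can be responsible, because $w,y,y'$ lie in one layer. Objects adjacent in $\hat G$ are at distance at most 3 in the original graph. Thus $B$ lies within distance 7 of $y$.

Now let $Y$ be big. By (F2), a big ball of radius 2 in $Y$ gives the required cover. Suppose there is none. Take the largest $\rho$ such that the graph induced on some big $Z_0\subseteq Y$ has no big ball of radius $\rho-1$. Then $3\le\rho\le7$.

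For $i=1,\dots,M$, take a big ball of radius $\rho$ in the graph induced on $Z_{i-1}$, with centre $q_i$. Delete from it the objects within distance $\rho-1$ of $q_i$ in $Z_0$, and call the remaining big set $Z_i$. For $z\in Z_M$, choose a path
$$q_i,\ p_i^1(z),\dots,p_i^{\rho-1}(z),\ z$$
in $Z_{i-1}$. Let $E_i(z)$ be the union of its inner objects. Among these, only $p_i^{\rho-1}(z)$ can meet a member of $Z_i$.

The set $E_i(z)$ misses $q_j$ for $j<i$, because the path lies in $Z_j$. It misses $q_j$ for $j>i$, since otherwise $z$ would be within distance 2 of $q_j$. The tests $(p_i^{\rho-1},p_j^a)$ are sparse, because balls of radius 2 in $Z_0$ are small. So Lemma 4 makes $E_i(z_s)$ and $E_j(z_t)$ disjoint whenever $i\ne j$ and $s\ne t$. This contradicts Lemma 3 with $A_i=q_i$. ∎

**Lemma 6.** *There is a constant $m$ with the following property. Let $(Q_i,S_i,Z_i)$, $1\le i\le m$, be nested covers of the same rank $\eta$, with $Q_i=\{q_i^1,\dots,q_i^\eta\}$. For each $z\in Z_m$ and all $i,r$, let $a_i^r(z)$ be a connected subset of a member of $S_i$ that meets $z$ and $q_i^r$.*

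*Then there are three indices and a big set $Z^*\subseteq Z_m$ such that $a_i^r(z)$ meets $q_j^r$ for all $z\in Z^*$, all $r$, and all $i<j$ among these indices.*

*Proof.* Choose a big $Z^*\subseteq Z_m$ on which the truth value of each statement "$a_i^r(z)$ meets $q_j^r$" is constant. Colour a pair $i<j$ with 0 if the statement holds for all $r$. Otherwise colour it with an $r$ for which it fails.

Three indices homogeneous in colour 0 prove the lemma. If there are none, Ramsey's theorem gives $M$ indices homogeneous in some colour $r\ge1$. For these indices put $A_i=q_i^r$ and $E_i(z)=a_i^r(z)$.

The set $E_i(z)$ misses $A_j$ for $j>i$ by the colouring, and for $j<i$ by nesting. Apply Lemma 4 to $Z^*$, and let $b_{is}\in S_i$ contain $E_i(z_s)$. The families $S_i$ have no common members, so this contradicts Lemma 3. ∎

We will also use the following **stabilisation**. Given a class of covers and a big set, take the least $\eta\ge0$ such that some big subset $Y'$ contains no member of the class of rank greater than $\eta$. Then $\eta\le\omega$. If $\eta\ge1$, every big subset of $Y'$ contains a member of rank exactly $\eta$.

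## 5. Combs

A **comb** $(Q,X,Z)$ with *spine* $\gamma$ consists of an arc $\gamma$, a nonempty clique $Q$, a big set $Z$, and a family $X$ of pairwise disjoint connected sets called *fingers*. We require the following.

- Each finger lies in a specified object not in $Q$, called its *owner*.
- Each finger meets every member of $Q$, and meets $\gamma$ in a nonempty connected set, called its *foot*.
- Each member of $Z$ meets some finger, and misses $\gamma$ and all members of $Q$.

A comb gives a cover by taking $S$ to be the set of owners. We use the terminology for covers accordingly. A *subcomb* $(X',Z')$ has the same spine and clique, with $X'\subseteq X$ and $Z'\subseteq Z$.

Order the fingers along $\gamma$. For $F\subseteq X$, let $\operatorname{hull}(F)$ be the smallest interval of $X$ containing $F$. For $z\in Z$ and $W\subseteq Z$, put
$$X(z)=\{x\in X:x\text{ meets }z\},\qquad I(z)=\operatorname{hull}(X(z)),$$
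$$W[F]=\{z\in W:X(z)\cap F\ne\emptyset\}.$$

One finger meets only a small set of objects. By cutting greedily at chromatic number $\chi(W[F])/4$, we obtain:

**(F3)** If $W[F]$ is big, then $F$ splits into consecutive parts $F_1<F_2<F_3$ with every $W[F_i]$ big.

**Construction 7.** Let $(Q,S,Z)$ be a cover and let $q\in Q$. The set $S$ is small. After shrinking $S$ and $Z$, we may therefore assume that $S$ is independent and $Z$ is connected.

For each $z\in Z$ in turn, draw an arc from $z$ towards $q$ inside a member of $S$. Stop when it first meets $q$ or an earlier arc. Choose the arcs so that no two end at the same point of $q$. The components of their union are trees, each contained in one member of $S$ and meeting $q$ in a single leaf.

Remove from the sphere a thin open neighbourhood of $q$ that misses $\bigcup Z$ and meets each tree only in a terminal segment. The component containing $\bigcup Z$ is a closed disk $\Delta_0$, and each tree meets $\partial\Delta_0$ exactly once. The trees are the fingers of a comb with clique $\{q\}$ and spine in $\partial\Delta_0$. It has at most $n$ fingers.

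### Rigid combs

A comb is **rigid** if it has the following two properties.

**(R1)** For every finger $x$, the set $\{z\in Z:x\in I(z)\}$ is small.

**(R2)** Let $(X',Z')$ be a subcomb, and let $u\colon Z'\to Z$ be a map such that $u(z)$ meets $z$. Suppose that $\{z\in Z':u(z)\text{ meets }x\}$ is small for every $x\in X'$. Then $I(u(z))\subseteq\operatorname{hull}(X')$ for some $z\in Z'$, where both intervals are taken in $X$.

**Lemma 8.** *Every comb has a rigid subcomb.*

*Proof.* Suppose first that every subcomb fails (R1). We construct decreasing subcombs $(X_i,Z_i)$ for $0\le i\le M$.

Let $x$ witness the failure in $(X_{i-1},Z_{i-1})$. Discard the objects meeting $x$. There remains a big set $Z_i$ of objects $z$ that meet a finger $x_i(z)\in X_{i-1}$ to the left of $x$ and another finger of $X_{i-1}$ to its right. Let $X_i$ consist of the fingers of $X_{i-1}$ to the right of $x$.

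Let $A_i$ be the smallest subarc of $\gamma$ containing the feet of all the $x_i(z)$. These subarcs are pairwise disjoint. Lemmas 4 and 3, applied on $Z_M$ with $E_i(z)=x_i(z)$, give a contradiction.

So some subcomb satisfies (R1), and then so do all its subcombs. Suppose they all fail (R2). Again we construct decreasing subcombs, letting $(X_i,Z_i)$ and $u_i$ witness the failure in $(X_{i-1},Z_{i-1})$. For $z\in Z_i$, the object $u_i(z)$ meets a finger $x_i(z)\in X_{i-1}$ outside the hull of $X_i$. Before the next step, shrink $Z_i$ so that:

- all the $x_i(z)$ lie on the same side of $X_i$;
- no member of $Z_i$ meets a finger of $X_{i-1}$ outside the hull of $X_i$.

The second requirement removes only a small set, by (R1).

Define the disjoint subarcs $A_i$ as before, and put $E_i(z)=x_i(z)\cup u_i(z)$ for $z\in Z_M$. Let $i<j$. The finger $x_i(z)$ misses both $x_j(z')$ and $u_j(z')$, the latter because $u_j(z')\in Z_i$. The test $(u_i,x_j)$ is sparse, because $x_j(z')\in X_i$.

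Apply Lemma 4. For $i\ne j$ and $s\ne t$, the sets $E_i(z_s)$ and $E_j(z_t)$ can now meet only if $u_i(z_s)$ meets $u_j(z_t)$. These two objects are distinct, since only the second meets $z_t$. This contradicts Lemma 3 with $b_{is}=u_i(z_s)$. ∎

### Excluding two kinds of comb

For $y,y'\in Z$ that meet, possibly with $y=y'$, define
$$\operatorname{hole}(y,y')=\operatorname{hull}\big(X(y)\cup X(y')\big)\setminus\big(X(y)\cup X(y')\big).$$
A comb is **flat** if $Z[X(y)]$ is small for every $y\in Z$. It is **solid** if $Z[\operatorname{hole}(y,y')]$ is small for every such pair. Both properties pass to subcombs, and neither depends on $Q$.

**Lemma 9.** *Some big set contains no flat comb and no solid comb.*

*Proof.* Stabilise the class of flat combs. If the resulting rank is positive, take $m$ nested flat combs of that rank. Apply Lemma 6, taking $a_i^r(z)$ to be one finger of the $i$-th comb that meets $z$, the same for all $r$. For some $i<j$, we get $Z^*\subseteq Z_i[X_i(q_j^1)]$. This contradicts flatness. So some big set contains no flat comb.

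Inside that set, stabilise the class of solid combs. Suppose the resulting rank $\eta$ is positive, and work in the resulting big set.

Take a solid comb of rank $\eta$ and pass to a rigid subcomb $(Q,X,Z)$. For a clique $K\subseteq Z$, let $F_K$ be the set of fingers meeting every member of $K$. If $|K|=\eta+1$, then $Z[F_K]$ is small. Otherwise, deleting the objects that meet a member of $K$ would give a solid comb of rank $\eta+1$.

By (F1), one small number $c$ bounds all these values $\chi(Z[F_K])$ and all values $\chi(Z[\operatorname{hole}(y,y')])$. Put
$$Z^+=\{y\in Z:\chi(Z[X(y)])>(\eta+1)c\}.$$
The set $Z\setminus Z^+$ is small, since otherwise it would give a flat subcomb.

Choose the next solid comb inside $Z^+$, and repeat this preparation until there are $m$ nested combs. Apply Lemma 6 as before. We obtain a comb $(Q,X,Z)$, with its number $c$ and set $Z^+$, and a later comb $(Q',X',Z')$ in $Z^+$. We also obtain a big set $Z^*\subseteq Z'\cap Z[F]$, where $F=F_{Q'}$. All intervals and holes below refer to the earlier comb.

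By (F3), split $F$ into $F_1<F_2<F_3$ with every $Z^*[F_i]$ big. By (R1), choose $z\in Z^*[F_2]$ with $I(z)$ disjoint from $F_1\cup F_3$. Let $u\in Z^+$ be the owner of a finger of $X'$ that meets $z$. Then $K=Q'\cup\{u\}$ is a clique of size $\eta+1$.

Suppose $I(u)\subseteq\operatorname{hull}(F)$. Every $q\in Q'$ has $\operatorname{hull}(F)\subseteq I(q)$. Hence each finger of $X(u)$ lies in $F_K$ or in $\operatorname{hole}(q,q)$ for some $q\in Q'$. This gives $\chi(Z[X(u)])\le(\eta+1)c$, contrary to $u\in Z^+$.

So $u$ meets a finger outside $\operatorname{hull}(F)$, say to its left. Then $F_1\subseteq F_K\cup\operatorname{hole}(u,z)$. Thus $\chi(Z[F_1])\le2c$, although $Z^*[F_1]$ is big. This contradiction shows that $\eta=0$. ∎

Stabilise the class of all covers inside the set given by Lemma 9. By Lemma 5, the resulting rank is positive. **For the rest of the paper, fix a big set $Y$ and a constant $\xi\ge1$ such that:**

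- $Y$ contains no flat comb, no solid comb, and no cover of rank greater than $\xi$;
- every big subset of $Y$ contains a cover of rank $\xi$.

The next lemma is our first use of pillars.

**Lemma 10.** *Let $(Q,X,Z)$ be a rigid comb in $Y$.*

*(a) A union of small subsets of $Z$ is small, provided that no finger meets members of two different subsets.*

*(b) If $P$ consists of few fingers, then $\{z\in Z:I(z)\cap P\ne\emptyset\}$ is small.*

*In particular, no comb in $Y$ has only few fingers.*

*Proof.* A big union as in (a) would give a flat subcomb.

For (b), apply Lemma 2 to $P$ and assign each relevant $z$ to the pillar of $I(z)$. The objects assigned to one pillar form a small set, by (R1). The objects assigned to pillars of one depth form a small set, by (a). The number of depths is small, which proves (b).

The last assertion follows from (b) and Lemma 8. ∎

**Lemma 11.** *Every big $W\subseteq Y$ contains big connected sets $W_1,W_2$ and at most five further objects, each disjoint from all members of $W_1\cup W_2$, with the following property. Some Jordan curve separates $\bigcup W_1$ from $\bigcup W_2$ and consists of at most $5k$ straight arcs, each contained in one of these five objects.*

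*Proof.* Use Lemma 5, Construction 7 and Lemma 8 to obtain a rigid comb $(\{q\},X,Z)$ in $W$, with its disk $\Delta_0$. By (F3) and (R1), split $X$ into intervals $X_1<X_2$ such that both sets $Z_i=\{z\in Z:I(z)\subseteq X_i\}$ are big.

The subcomb $(X_1,Z_1)$ is not solid. So there are $y,y'\in Z_1$ for which $W_1=Z_1[\operatorname{hole}(y,y')]$ is big. Put $W_2=Z_2$.

Let $x<x'$ be the extreme fingers meeting $y\cup y'$. Join their feet by an arc $\alpha$ in $(x\cup y\cup y'\cup x')\cap\Delta_0$. Extend $\alpha$ to a Jordan curve, using the terminal segments of $x,x'$ and an arc in $q$. This curve lies in $q,y,y'$ and the owners of $x,x'$. Delete from $W_1$ and $W_2$ all objects meeting any of these five, and pass to big components.

Each member of $W_1$ is joined within $\Delta_0\setminus\alpha$, by a finger of the hole, to the part of the spine between the two feet. Each member of $W_2$ is joined, by a finger of $X_2$, to the complementary part of $\partial\Delta_0$. Hence the Jordan curve separates $\bigcup W_1$ from $\bigcup W_2$.

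It remains to straighten the curve. Call a closed curve in the five objects *odd* if it crosses a generic path from $\bigcup W_1$ to $\bigcup W_2$ an odd number of times. Closed curves within one atom of these objects are even, because the atom is a disk missing both unions.

Choose an odd curve that is a concatenation of as few paths as possible, each within one such atom. No atom is used twice. Otherwise a connection inside that atom would split the curve into two curves with fewer paths, one of them odd. So there are at most $5k$ paths. By (P), replace each by a straight arc in the same atom. This preserves parity.

In the plane graph formed by these arcs, take a shortest odd closed walk consisting of at most $5k$ of their subarcs. A repeated vertex would split it into two shorter walks of this form, one of them odd. Therefore it is a Jordan curve. ∎

## 6. Pillars on the scales

Fix a rigid comb $(Q,X,Z)$ in $Y$ with spine $\gamma$ and at most $n$ fingers. Number the fingers consecutively from 0, and put $L=\lceil\log n\rceil$.

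A *block of level $j$* is an interval $[a2^j,(a+1)2^j)\subseteq[0,2^L)$, where $a$ is an integer and $0\le j\le L$. Let $D(z)$ be the smallest block containing $I(z)$, and let $\ell(z)$ be its level.

If $D(z)=D$, then $I(z)$ contains the last finger of the left half of $D$, or the only finger of $D$ at level 0. So (R1) and Lemma 10 give two facts.

**(B1)** Each set $\{z:\ell(z)=j\}$ is small. Hence $Z$ has a proper colouring with few colours.

**(B2)** If $\mathcal P$ consists of few blocks, then the objects $z$ for which $D(z)$ contains a block of $\mathcal P$ form a small set. Indeed, there are at most $(L+1)|\mathcal P|$ possibilities for $D(z)$.

**Proposition 12.** *There are a big set $Z^\circ\subseteq Z$ and, for each $q\in Z$, a set $\mathcal P(q)$ of few blocks, with the following property. Let $q\in Z$ and $u,v\in Z^\circ$. If $u$ is adjacent to both $q$ and $v$, and $I(u)\subseteq D(v)$, then $D(v)$ contains a block of $\mathcal P(q)$.*

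*Proof.* Steps 1–3 are carried out separately for each level $j$.

**Step 1: disjoint territories.** For a block $D$ of level $j$, put $Z_D=\{z\in Z:I(z)\subseteq D\}$. Let $B_D$ consist of the members of $Z_D$ that meet a member of $Z_{D'}$ for some other block $D'$ of level $j$. Put $U_D=Z_D\setminus B_D$.

The set $B_D$ is small. Otherwise, apply (R2) to the subcomb $(X\cap D,B_D)$, letting $u(z)$ be a neighbour from another block. Such a neighbour meets no finger of $D$. So the hypothesis of (R2) holds and its conclusion fails.

Define the *territory* $T_D$ to be the complement of the component of $\mathbb S^2\setminus\bigcup U_D$ that contains $\gamma$.

The territories of level $j$ are pairwise disjoint. Indeed, for $D'\ne D$, every object of $U_{D'}$ misses $\bigcup U_D$ and is joined to $\gamma$ by a finger that also misses $\bigcup U_D$. So $\bigcup U_{D'}$ misses $T_D$, and symmetrically. If $T_D$ and $T_{D'}$ had a common point, follow a path from it to $\gamma$. The first point of this path in $\bigcup U_D\cup\bigcup U_{D'}$ would lie in both territories, a contradiction.

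**Step 2: exceptional blocks.** Let $H$ be a set of pairwise disjoint atoms. An *$H$-junction* is a component of some $T_D\setminus\bigcup H$ whose closure meets at least three atoms of $H$. We call it *incident* with those atoms.

The bipartite incidence graph is planar: draw a tree in each junction to its incident atoms, and contract the trees and the atoms. If this graph has $e$ edges, there are at most $e/3$ junctions. Euler's formula gives $e\le2(|H|+e/3)$, so $e\le6|H|$. Thus at least half of the atoms of $H$ are incident with at most 12 junctions each.

Call these atoms a *batch*, with *ambient set* $H$. Delete them and repeat with the remaining set. This partitions the original set into at most $1+\log|H|$ batches.

By (B1), the atoms of the objects in $Z$ can be partitioned into few sets of pairwise disjoint atoms: use the colour of the object and the position of the atom in its list. Apply the procedure above to each of these sets. There are few batches in total.

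Call $D$ *exceptional* for an atom $h$ if either $h\subseteq T_D$, or $h$ is incident with an $H$-junction in $T_D$, where $H$ is the ambient set of the batch of $h$. Each atom has at most 13 exceptional blocks of level $j$.

Let $\mathcal P(q)$ consist of the exceptional blocks of all atoms of $q$, over all levels. Then $|\mathcal P(q)|\le13k(L+1)$, so these blocks are few.

**Step 3: non-exceptional neighbours.** We claim that
$$W_D=\{u\in U_D: u\text{ meets some }q\in Z\text{ with }D\notin\mathcal P(q)\}$$
is small.

Suppose it is big, and apply Lemma 11 to it. The resulting Jordan curve lies in $\bigcup U_D$. Let $\Delta$ be its closed side not containing $\gamma$, so $\Delta\subseteq T_D$. Some big set $W\subseteq W_D$ lies in the interior of $\Delta$, and its members miss the objects that carry $\partial\Delta$.

For $u\in W$, choose $q(u)$ as in the definition of $W_D$. Choose an atom $h(u)$ of $q(u)$ that meets $u$, and a component $p(u)$ of $h(u)\cap\Delta$ that meets $u$. Since $D$ is not exceptional for $h(u)$, this atom is not contained in $\Delta$. So $p(u)$ meets $\partial\Delta$.

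The boundary consists of at most $5k$ straight arcs. After shrinking $W$, all the $p(u)$ meet the same arc $\sigma$, contained in an object $y\in U_D$. Each $q(u)$ meets $y$. Also $q(u)\ne y$, because $D\in\mathcal P(y)$.

By (F2), the objects $q(u)$ form a small set. Shrink $W$ again so that they form an independent set and all the $h(u)$ have the same position in their lists. Distinct atoms $h(u)$ are now disjoint. Each meets $\sigma$ in a connected set, so $h(u)$ determines $p(u)$.

Thus the sets $p(u)$ are the fingers of a comb in $Y$ with spine $\sigma$, clique $\{y\}$ and big set $W$. Passing to a subcomb, we may assume one of two cases.

*Case 1: every finger meets $\partial\Delta\setminus\sigma$.* Let $p_1<p_2<p_3$ be fingers. By alternation, any connected subset of $\Delta$ that meets $p_1$ and $p_3$ also meets $p_2$. All holes are therefore empty. So the comb is solid, contrary to the choice of $Y$.

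*Case 2: no finger meets $\partial\Delta\setminus\sigma$.* Suppose three fingers come from one batch, with ambient set $H$. Let $p\subseteq h$ be the middle one. Let $g$ and $g'$ be the atoms of $H$ nearest to $h$ along $\sigma$, one on each side. They are distinct because $\sigma$ is straight.

Walk along $\sigma$ from $g$ towards $h$. Go around $p$ along the boundary of a thin neighbourhood of $p$ in $\Delta$, and continue along $\sigma$ to $g'$. This is possible because $p\cap\partial\Delta=h\cap\sigma$ is connected. Apart from its ends, the walk avoids $\bigcup H$, and it can be joined to $p$ within the thin neighbourhood.

Hence $g,h,g'$ are incident with a common $H$-junction in $T_D$. This makes $D$ exceptional for $h$, a contradiction. So each batch supplies at most two fingers. The comb then has few fingers, contrary to Lemma 10. This proves the claim.

**Step 4: colouring.** For each level $j$, put
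$$N_j=\{z\in Z:\ell(z)=j\}\ \cup\bigcup_{D\text{ of level }j}(B_D\cup W_D).$$
By (B1), Steps 1 and 3, and Lemma 10(a), every $N_j$ is small. By (F1), we can fix proper colourings of all the $N_j$ from one palette of small size.

For $z\in Z$, let $J(z)$ be the longest interval of levels that starts at $\ell(z)$ and satisfies $z\in N_j$ for all $j\in J(z)$. Apply Lemma 2 to $\{0,\dots,L\}$, and let $j(z)$ be the pillar of $J(z)$. Label $z$ by the depth of $j(z)$ and its colour in $N_{j(z)}$.

The number of labels is small, so some label class $Z^\circ$ is big. Adjacent members $u,v$ of $Z^\circ$ have distinct pillars of equal depth. Therefore
$$J(u)\cap J(v)=\emptyset. \tag{1}$$

Finally, let $q,u,v$ be as in the proposition, and suppose $D(v)$ contains no block of $\mathcal P(q)$. Since $I(u)\subseteq D(v)$, we have $\ell(u)\le\ell(v)$. For $\ell(u)\le j\le\ell(v)$, the level-$j$ block $D$ containing $I(u)$ lies in $D(v)$, so $D\notin\mathcal P(q)$. Hence $u\in B_D\cup W_D\subseteq N_j$. It follows that $\ell(v)\in J(u)\cap J(v)$, contradicting (1). ∎

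## 7. Proof of Theorem 1

We construct nested covers $(Q_i,S_i,Z_i)$ of rank $\xi$ for $1\le i\le m$, starting with $Z_0=Y$.

At step $i$, choose a cover of rank $\xi$ in $Z_{i-1}$, with clique $Q_i=\{q_i^1,\dots,q_i^\xi\}$ and middle set $S_i$. Apply Construction 7 with $q_i^1$ and pass to a rigid subcomb $\mathcal C_i$. Proposition 12 gives a big set $Z_i^\circ$ and sets of blocks $\mathcal P_i(\cdot)$. Write $I_i(\cdot)$ and $D_i(\cdot)$ for the intervals and blocks of $\mathcal C_i$.

For each $h<i$, delete from $Z_i^\circ$ all objects $v$ such that $D_h(v)$ contains a block of $\mathcal P_h(q_i^1)$. By (B2), the remaining set $Z_i$ is big. This completes step $i$.

For $z\in Z_m$, choose a finger $x_i(z)$ of $\mathcal C_i$ that meets $z$, and let $s_i(z)\in S_i$ be its owner. Apply Lemma 6 with
$$a_i^1(z)=x_i(z),\qquad a_i^r(z)=s_i(z)\quad(r>1).$$
We obtain indices $h<i<j$ and a big set $Z^*\subseteq Z_m$. Put
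$$q=q_i^1,\qquad v=q_j^1,\qquad u(z)=s_i(z),\qquad X'=\{x_h(z):z\in Z^*\}.$$
By Lemma 6 and nesting, the following hold for all $z\in Z^*$.

- Every finger of $X'$ meets $v$, and its owner is adjacent to all members of $Q_i$.
- The object $u(z)$ is adjacent to $q$, $v$ and $z$.
- The objects $q$, $v$ and $u(z)$ lie in $Z_h\subseteq Z_h^\circ$, and $v\in Z_i$.

Let $x\in X'$ have owner $s$. Then $Q_i\cup\{s\}$ is a clique of size $\xi+1$. The set $\{z\in Z^*:u(z)\text{ meets }x\}$ is small. Otherwise, after deleting the objects that meet $s$, this set would form a cover of rank $\xi+1$ in $Y$, together with that clique and the corresponding objects $u(z)$.

So (R2) applies to the subcomb $(X',Z^*)$ of $\mathcal C_h$. It gives some $z\in Z^*$ with
$$I_h(u(z))\subseteq\operatorname{hull}(X')\subseteq I_h(v)\subseteq D_h(v).$$
By Proposition 12, $D_h(v)$ contains a block of $\mathcal P_h(q)$. But all such objects were deleted in forming $Z_i$, and $v\in Z_i$. This contradiction completes the induction and proves Theorem 1. ∎
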